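\documentclass[letterpaper,onecolumn,pre]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathsf{H}}

\begin{document}

\title{Normal diffusion in periodic Lorentz gases with gaps: a proof in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a periodic Lorentz gas of disjoint hard spheres, in any dimension $d\ge3$, diffuses normally if and only if no slab of positive width fits between the spheres. Without such a slab, the rescaled trajectory converges to a nondegenerate Brownian motion and the mean-squared displacement is asymptotically linear. With one, the displacement is Gaussian on the scale $\sqrt{t\log t}$, with an explicit covariance. We also obtain the growth exponents of the moments from the tail of the free path, and show that the collision map mixes exponentially. Nothing is assumed about the horizon or about the complexity of the singularities.
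\end{abstract}

\maketitle

In the periodic Lorentz gas, a point particle flies through a crystal of fixed hard spheres and bounces off them elastically. The motion is deterministic, and the problem is to deduce from it the law of the displacement $\rr(t)$ at long times.

For planar arrays the answer is known. If free flights are bounded (\emph{finite horizon}), then $\rr(t)/\sqrt t$ is asymptotically Gaussian \cite{BS} and the collision map mixes exponentially \cite{Y98}. Open corridors do not spoil the exponential mixing \cite{C99}, but they change the scale to $\sqrt{t\log t}$, as Bleher predicted \cite{Bl} and Sz\'asz and Varj\'u proved \cite{SV}.

A higher-dimensional crystal can have gaps of several dimensions. Sanders \cite{San} argued, from heuristics and from simulations with $d=3$, that only gaps of codimension one cause superdiffusion. He also predicted that the $q$th moment grows with exponent $\max(q/2,q-c)$ when the largest gap has codimension $c$. Dettmann \cite{Det} refined this picture and predicted the superdiffusive covariance. N\'andori, Sz\'asz and Varj\'u \cite{NSV} proved its geometric part, which concerns a single free flight. The dynamical part has remained open, except when the radii are first sent to zero \cite{MT}.

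The main obstacle is present even for finite horizon. Tangential collisions cut wave fronts into pieces, and the results of Chernov \cite{C94} and of B\'alint and T\'oth \cite{BT08} assume a bound on the number of pieces, the \emph{complexity}. The complexity can grow exponentially \cite{BT12}. Very recently, Canestrari, Chen and Liverani \cite{CCL} removed the assumption for spheres in dimension three with finite horizon, proving exponential mixing and a nondegenerate central limit theorem. Theirs is the strongest unconditional result known to us.

Here we treat every dimension and every horizon, and prove Sanders' predictions for disjoint spheres. We give each itinerary a weight, essentially its largest inverse Jacobian, which bounds its probability from above. The main step is to show that the weights of all itineraries of length $n$ add up to at most $e^{o(n)}$, however finely phase space is cut. It follows that itineraries close to a tangency have exponentially small total weight, and this leads to a coding by a full shift. That such a ``pressure gap'' produces a good coding is a known principle \cite{BM,Cl}. What is new is the proof of the gap for billiards.

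\paragraph{Model and results:-}
Fix $d\ge3$, a lattice $\LL\subset\mathbb R^d$, and a nonempty $\LL$-periodic family of pairwise disjoint closed balls, finitely many per cell. Their radii may differ. Let $\tau_{\min}>0$ be the least distance between two balls. The particle starts uniformly in the free part of a cell, with an isotropic unit velocity $v$. We write $\mean{\cdot}$ for the corresponding mean, and $F(t)$ for the probability of no collision up to time $t$.

A set is \emph{free} if it meets no open ball. Let $g\le d-1$ be the largest dimension of a free affine subspace, so that $g=0$ means finite horizon. A \emph{free slab} is a maximal free region bounded by two distinct parallel hyperplanes. There are finitely many modulo $\LL$ \cite{NSV}. If the slab $H$ has width $W_H$ and unit normal $\nn_H$, and its translates fill a fraction $f_H$ of the free volume, put
\begin{equation}\label{A}
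A=\frac{|S^{d-2}|}{(d-1)\,|S^{d-1}|}\sum_H f_HW_H\,(I-\nn_H\otimes\nn_H).
\end{equation}

\begin{theorem}\label{T1}
(a) If there is no free slab, then $t\mapsto\rr(nt)/\sqrt n$ converges in law to a Brownian motion with positive definite covariance $\Sigma$, and $\mean{\rr(t)\otimes\rr(t)}/t\to\Sigma$. In particular $\mean{|\rr(t)|^2}\sim2dDt$ with $0<D<\infty$.

(b) If there is a free slab, then $\rr(t)/\sqrt{t\log t}$ converges in law to the centred Gaussian with covariance $A\ne0$, and $\mean{|\rr(t)|^2}\asymp t\log t$.
\end{theorem}

\begin{theorem}\label{T2}
If $-\log F(t)/\log t\to\alpha\in[1,\infty]$, then for every $q>0$
\[
\gamma(q):=\lim_{t\to\infty}\frac{\log\mean{|\rr(t)|^q}}{\log t}=\max(q/2,\ q-\alpha).
\]
This applies with $\alpha=d-g$ if $g\ge1$ and some free subspace of dimension $g$ has positive distance from the balls, and with $\alpha=\infty$ if $g=0$.
\end{theorem}

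Let $M$ be the space of outgoing collision states $(q,v)$ modulo $\LL$. The collision map $T$ preserves the probability measure $d\mu\propto(v\cdot\nn)\,dq\,dv$, where $\nn$ is the outward normal to the ball.

\begin{theorem}\label{T3}
For H\"older functions $f_1,f_2$ on $M$, the covariance of $f_1$ and $f_2\circ T^n$ under $\mu$ decays exponentially in $n$.
\end{theorem}

Besides standard Jacobian formulas, we use two facts from billiard theory.

(I) For every such array and lattice, the flow on $\mathbb R^d/\LL$ is ergodic, and hence so is $T$. This is a case of Sim\'anyi's theorem \cite{Sim}, which rests on \cite{SC,BCST}. Moreover $T$ is mixing \cite{SC,BCST}; see also Remark~2.4 of \cite{CCL}. We need mixing only for Theorem~\ref{T3}.

(II) If there is a free slab, then $F(t)\sim\sum_HF_H(t)$, where $F_H(t)$ is the probability of staying in $H$ up to time $t$. If $g=d-1$ but there is no free slab, then $F(t)=t^{-\alpha+o(1)}$ with $\alpha=\min\{2,(d+2)/(d-2)\}>1$. These are Theorems~1 and~2 of \cite{NSV}.

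Below, $C$ and $\sigma$ are positive constants that may change from line to line. They depend only on the array and on parameters already fixed.

\paragraph{Long free paths:-}
We start with two elementary bounds. The first uses the Fourier method of \cite{BGW}.

\begin{lemma}\label{free}
(a) There is a finite set $\Xi$ of nonzero dual lattice vectors such that the direction $v$ of any free segment of length $L$ satisfies $|\xi\cdot v|\le C/L$ for $d-g$ linearly independent $\xi\in\Xi$. Hence $F(t)\le Ct^{-(d-g)}$.

(b) If a flight of length $\tau$ begins or ends at a collision with $|v\cdot\nn|=c$, then $\tau\le Cc^{-2d}$.
\end{lemma}

\begin{proof}
(a) Let $\chi\ge0$ be smooth, periodic, and positive exactly on the open balls. By compactness of the torus and the Grassmannian, its integral over any flat $(g+1)$-dimensional disc of a fixed large radius is bounded below. So its mean over any affine subspace of dimension greater than $g$ is at least some $m>0$. Choose $\Xi$ so that the nonzero frequencies outside $\Xi$ have $\sum|\hat\chi(\xi)|<m/2$.

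Let $W$ be the span of the $\xi\in\Xi$ with $|\xi\cdot v|\le C_1/L$, and suppose that $\dim W<d-g$. The part of the Fourier series with frequencies in $W$ is the mean of $\chi$ along $W^\perp$, so it is at least $m$ everywhere. The average of $\chi$ along the segment is therefore at least $m/2-\|\hat\chi\|_1/(\pi C_1)$. For large $C_1$ this is positive, which is impossible.

(b) By time reversal, assume that the flight begins at the collision, on a ball of radius $a$. Its backward extension contains a point $p$ at depth at least $ac^2/2$ in the ball, within distance $a$ of the collision. By the pigeonhole principle on the torus, there is $s\in[2a,Cc^{-2d}]$ with $\operatorname{dist}(sv,\LL)<ac^2/2$. Then $p+sv$ lies in an open ball, so $\tau\le s$.
\end{proof}

By (a), every flight vector lies within a bounded distance of one of the finitely many hyperplanes $\xi^\perp$. If $g=0$, flights are bounded. If a $g$-dimensional subspace has a free neighbourhood, then directions within a small multiple of $1/t$ of it give $F(t)\ge C^{-1}t^{-(d-g)}$, as in \cite{San}. This proves the last sentence of Theorem~\ref{T2}.

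Let $\tau$ be the flight length on $M$ and $\bar\tau$ its mean. Since $F(t)=\bar\tau^{-1}\int(\tau-t)_+\,d\mu$,
\begin{equation}\label{tail}
\mu(\tau>t)\le CF(t/2)/t .
\end{equation}

\paragraph{Paths with a prescribed itinerary:-}
A \emph{word} is a sequence of balls $(O_0,\dots,O_n)$ with $O_k\ne O_{k+1}$. Words are counted modulo lattice translations, and $a_k$ is the radius of $O_k$. Given points $q_k\in O_k$, put $\tau_k=|q_{k+1}-q_k|$ and $v_k=(q_{k+1}-q_k)/\tau_k$.

We call $x=(q_k)$ a \emph{path} if for each $0<k<n$ either $v_k=v_{k-1}$, in which case we put $c_k=0$, or
\[
q_k\in\partial O_k,\qquad v_k-v_{k-1}=2c_k\nn_k,\qquad c_k>0 .
\]
Thus a path goes straight through $O_k$ or is reflected there with cosine $c_k$, and it ignores all other balls. These are the conditions for a minimum of $\sum\tau_k$ over the solid balls. Hence \emph{every word has a path with any prescribed ends} $q_0\in O_0$ and $q_n\in O_n$. Finding orbits by minimizing length is classical; see, e.g., \cite{BMS}.

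A path is \emph{reflecting} if all $q_k\in\partial O_k$ and all $c_k>0$, where $c_0=v_0\cdot\nn_0$ and $c_n=-v_{n-1}\cdot\nn_n$. It is a \emph{segment} of a true orbit if, in addition, no flight meets a third ball. An index $k$ is \emph{good} if $c_k\ge\theta$, where $\theta>0$ will be fixed in \eqref{theta}.

The next lemma uses a finite-difference version of the usual monotone quadratic form \cite{LW}. A non-infinitesimal description of fronts also appears in \cite{CCL}.

\begin{lemma}\label{contr}
There is $\lambda=\lambda(\theta)\in(0,1)$ with the following property. Let $x,x'$ be paths with the same word, let $\Delta$ denote their difference, and put $\delta=|\Delta q_0|+|\Delta q_n|$. Let $G(k)$ be the smaller of the numbers of good indices of $x$ in $(0,k)$ and in $(k,n)$. Then $\sum_k|\Delta v_k|^2\le C\delta^2$, and for $0<k<n$
\[
|\Delta v_{k-1}|+|\Delta v_k|+\sqrt{c_k}\,|\Delta q_k|\le C\delta\lambda^{G(k)} .
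\]
In particular, a reflecting path is determined by its word and its ends.
\end{lemma}

\begin{proof}
Put $Q_k^+=\Delta q_k\cdot\Delta v_k$ and $Q_k^-=\Delta q_k\cdot\Delta v_{k-1}$. If $q$ is on a sphere of radius $a$ and $q'$ is in the ball, then $(q-q')\cdot\nn(q)\ge|q-q'|^2/2a$. Therefore
\begin{equation}\label{Q}
Q_k^+-Q_k^-\ge\frac{c_k+c_k'}{a_k}|\Delta q_k|^2,\qquad
Q_{k+1}^--Q_k^+=\frac{\tau_k+\tau_k'}2|\Delta v_k|^2 .
\end{equation}
So $Q_0^+\le Q_1^-\le Q_1^+\le\dots\le Q_n^-$. Let $m=\max(|Q_0^+|,|Q_n^-|)$. Then $\tau_{\min}\sum|\Delta v_k|^2\le2m$ and $m\le\delta\max|\Delta v_k|$, which give $m\le C\delta^2$ and the first claim.

At a good index $i$, \eqref{Q} gives $|Q_i^\pm|\le C(Q_{i+1}^--Q_{i-1}^+)$. If $Q_{i-1}^+\ge0$, it follows that $Q_{i+1}^-\ge(1+C^{-1})Q_{i-1}^+$. If $Q_{i+1}^-\le0$, it follows that $|Q_{i-1}^+|\ge(1+C^{-1})|Q_{i+1}^-|$. Use every second good index, moving to the right from a positive value and to the left from a negative one. This gives $|Q_{k-1}^+|+|Q_{k+1}^-|\le Cm\lambda^{2G(k)}$, and \eqref{Q} finishes the proof.
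\end{proof}

The reflecting paths with a given word can thus be parametrized by $(q_0,q_n)$. In these coordinates $\mu$ has a density proportional to the \emph{weight}
\begin{equation}\label{w}
w(x)=\frac{\prod_{k=0}^{n-1}c_kc_{k+1}\tau_k^{1-d}}{\det\HH}
=\frac{c_0c_n}{\tau_0^{d-1}\prod_{k=1}^{n-1}\det(I+\tau_kB_k)} .
\end{equation}
Both expressions are standard. The first is the mixed Hessian determinant of the generating function (cf.\ \cite{BTr}). In it, $\HH$ is the second variation of the length,
\[
\HH(u)=\sum_{k=0}^{n-1}\frac{|P_k(u_{k+1}-u_k)|^2}{\tau_k}+\sum_{k=1}^{n-1}\frac{2c_k}{a_k}|u_k|^2,
\]
where $u_k\perp\nn_k$, $u_0=u_n=0$, and $P_k$ projects onto $v_k^\perp$. In the second, $B_k$ is the curvature, just after the $k$th reflection, of the front emitted from the point $q_0$. A flight changes $B$ to $(B^{-1}+\tau)^{-1}$. A reflection adds an operator with eigenvalues $2/(a_kc_k)$, once, and $2c_k/a_k$, $d-2$ times \cite{BCST3}.

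We need two properties of $w$. First, let $S_j(u)$ be the minimum of $\HH$ subject to $u_j=u$. This is a Schur complement, and $2c_j/a_j\le S_j\le C$. Hence
\begin{equation}\label{split}
w(x)=\frac{w(x_{[0,j]})\,w(x_{[j,n]})}{\det S_j},\qquad C^{-1}\le\frac1{\det S_j}\le Cc_j^{1-d}.
\end{equation}

Second, two reflecting paths with the same word satisfy
\begin{equation}\label{dist}
|\log w(x)-\log w(x')|\le C\sum_{k=0}^n\frac{|\Delta q_k|+|\Delta v_k|}{\underline c_k},
\end{equation}
where $\Delta v_n=0$ and $\underline c_k$ is the least of the $c_i,c_i'$ with $|i-k|\le1$. For the numerator of the first expression in \eqref{w} this is clear. For the determinant, extend $\HH$ by the identity in the normal directions. This gives a block tridiagonal matrix, bounded below by $\operatorname{diag}(c_k/C)$, whose blocks are uniformly Lipschitz in the adjacent $q_i$ and $v_i$. Now integrate $d\log\det\HH=\operatorname{tr}(\HH^{-1}d\HH)$ along the straight line between the two matrices.

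For a set $E$ of segments and a function $f\ge0$, define
\[
Z(E;f)=\sum_{\text{words }\omega}\ \sup\{f(x)w(x):x\in E\text{ has word }\omega\}.
\]
We write $Z(E)$ when $f=1$, and $Z_n(f)$ when $E$ consists of all segments with $n$ flights. Integration over $(q_0,q_n)$ gives
\begin{equation}\label{upper}
\mu(E)\le CZ(E).
\end{equation}
A word is determined by its pieces. So if we split segments at prescribed indices, $Z$ is at most the product of the $Z$'s of the pieces, times the factors in \eqref{split}. A split at a good index costs only a constant.

We shall once need segments with \emph{free ends}, for which $q_0$ or $q_n$ lies inside a flight, at distance at least $\tau_{\min}$ from the adjacent collision of the segment. At such an end, the word records the lattice cell of the point, and the sphere is replaced by the hyperplane perpendicular to the flight, so that the cosine is $1$. Formulas \eqref{w} and \eqref{split} remain valid, and so does uniqueness.

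\paragraph{Counting itineraries:-}
We first prove a crude bound, which controls the infinitely many possible flights.

\begin{lemma}\label{crude}
There is $C_0\ge1$, independent of $\theta$, such that $Z_n\big(\prod_{k=0}^nc_k^{-1/2}\big)\le C_0^n$ for $n\ge1$. For $n\ge2$ this also holds with free ends.
\end{lemma}

\begin{proof}
Let $t_k$ be the time at $q_k$. Let $y(t)$ be continuous and piecewise linear, with $y(t_0)=0$, initial slope $1$, and a jump $2c_ky(t_k)/a_k$ in slope at $t_k$. For $0<k<n$ put $b_k=y'(t_k+)/y(t_k)$, so that $2c_k/a_k\le b_k\le C$. By induction, $B_k$ is at least $b_kI$ plus a rank-one operator with eigenvalue $2(c_k^{-1}-c_k)/a_k$. Hence
\begin{equation}\label{det}
\det(I+\tau_kB_k)\ge C^{-1}(1+\tau_kb_k)^{d-2}\,\tau_k/c_k .
\end{equation}

We claim that two segments with the same word up to $O_k$, and with $b_k,b_k'\le\beta$, have $|\Delta v_k|\le C\beta$. We may assume that $\beta$ is small. By convexity, $y\ge y(t_k)/2$ on $[t_k-1/(2\beta),t_k]$, and this interval lies to the right of $t_0$. Adding the jumps in slope shows that the collisions in it have $\sum c_i\le C\beta$. Let $j$ be the last index before this interval. Define $j'$ likewise for $x'$, and assume $j\ge j'$. Both segments turn by at most $C\beta$ at the indices in $(j,k]$. So $v_k$ and $v_k'$ are within $C\beta$ of the directions of the chords $q_k-q_j$ and $q_k'-q_j'$. These chords differ by a bounded vector, and the first has length at least $1/(4\beta)$. The claim follows.

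Let $n\ge2$, and prescribe the dyadic sizes of all $\tau_k\asymp L_k$ and of the interior $c_k$ and $b_k\asymp\beta_k$. Each flight vector is near one of finitely many hyperplanes, so there are at most $CL_0^{d-1}$ choices for the first two entries of the word. Given the word up to $O_k$, the claim also confines the next flight to a cone of aperture $C\beta_k$. This leaves at most $CL_k(1+L_k\beta_k)^{d-2}$ choices for the next entry. By \eqref{w} and \eqref{det}, the segments with the prescribed sizes contribute at most $C^n\prod_{0<k<n}c_k^{1/2}$.

Given the size of $c_k$, each of $b_k,\tau_{k-1},\tau_k$ has at most $C(1+|\log c_k|)$ possible sizes, by the bounds on $b_k$ and Lemma~\ref{free}(b). The sum of $c^{1/2}(1+|\log c|)^3$ over dyadic $c\le1$ converges, which proves the bound. For $n=1$, flights of size $L$ contribute at most $C\sup c_0^{1/2}\le CL^{-1/(4d)}$, and this is summable over dyadic $L$.
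\end{proof}

Now fix $\theta$, and with it $\lambda$, by
\begin{equation}\label{theta}
C_0^2(2\theta)^{1/20}=e^{-1}.
\end{equation}
A \emph{link} is a segment with no good interior index. Its \emph{height} is $h=\sum(1+|\log c_k|)$, summed over its indices, ends included. The good interior indices divide any segment $x$ into links, and $h(x)$ denotes their total height. Lemma~\ref{crude} gives
\begin{equation}\label{links}
Z(\text{links};e^{h/8})\le\sum_{m\ge1}(eC_0)^m\theta^{3(m-1)/8}<\infty,\qquad Z_n(e^{h/8})\le(eC_0)^n .
\end{equation}

A segment is \emph{$s$-regular} if all its links have height at most $s$. For such segments we can reverse \eqref{upper}, in the spirit of the volume lemma \cite{Bow}. The true orbits with a given word may form a very thin set. We therefore fill it out with paths that are allowed to clip other balls, and check that the enlarged sets are still disjoint.

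\begin{lemma}\label{vol}
Let $E$ be a set of $s$-regular segments with $n$ flights, and let $0\le j<n$. Let $E_j\subset M$ be the set of states $(q_j,v_j)$ of all reflecting paths whose word occurs in $E$. Then $Z(E)\le Ce^{6ds}\mu(E_j)$, with $C$ independent of $n$ and $s$.
\end{lemma}

\begin{proof}
For each word choose $x\in E$ whose weight is at least half the supremum. Consider all paths $x'$ with this word whose ends lie on the spheres, within $\delta=\delta_0e^{-3s}$ of the ends of $x$. Here $\delta_0$ is a small constant.

The segment $x$ has all $c_k\ge e^{-s}$, and its links have fewer than $s$ flights. Lemma~\ref{contr} therefore gives $|\Delta v_k|\le C\delta$ and $|\Delta q_k|\le C\delta e^{s/2}$, and the sum of these differences over $k$ is at most $C\delta se^{s/2}$. So $x'$ is reflecting, with $c_k'\ge e^{-s}/2$, and \eqref{dist} gives $w(x')\ge w(x)/2$. Motion along a fixed word preserves $\mu$. Hence the states $(q_j',v_j')$ fill a subset of $E_j$ of measure at least $C^{-1}\delta^{2d-2}w(x)$.

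A flight of $x'$ enters a third ball to a depth of at most $C\delta e^{s/2}$. A line entering a ball of radius $a$ with cosine $c$ reaches a depth of at least $ac^2/2$. For small $\delta_0$, third balls are thus entered only with cosine less than $e^{-s}/2$. So $x'$ and its word can be recovered from $(q_j',v_j')$, forwards and backwards in time, by the rule: reflect exactly at those balls which are met with cosine at least $e^{-s}/2$. The subsets belonging to different words are therefore disjoint, and we add their measures.
\end{proof}

The main estimate follows by choosing the threshold $s$ according to the segment. Let $X_s(x)$ be the total height of those links of $x$ whose height exceeds $s$.

\begin{lemma}\label{main}
For every $\eta>0$ there are $s$ and $C_\eta$ such that $Z_n(e^{X_s/16})\le C_\eta e^{\eta n}$ for all $n$. In particular, $Z_n(1)\le C_\eta e^{\eta n}$.
\end{lemma}

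\begin{proof}
Put $M_0=16\log(eC_0)$. By \eqref{links}, segments with $h(x)>M_0n$ contribute at most $1$.

Choose an integer $J\ge14dM_0/\eta$ and a large $s_0$, and put $s_i=(112d)^is_0$ and $s=s_J$. If $h(x)\le M_0n$, there is an $i<J$ such that the links with height in $(s_i,s_{i+1}]$ have total height at most $M_0n/J$. Fix this $i$. Call these links \emph{medium}, and call the links higher than $s_{i+1}$ \emph{tall}. There are at most $M_0n/(Js_i)$ medium links, and only tall links contribute to $X_s$.

There are at most $M_0n/s_0$ medium and tall links in all. For large $s_0$, their positions and types can therefore be chosen in at most $Ce^{\eta n/2}$ ways. Fix one choice and split at the ends of these links, at a constant cost each. The remaining stretches are $s_i$-regular, so each contributes at most $Ce^{6ds_i}$ by Lemma~\ref{vol}. Pair each stretch, except a final one, with the link that follows it.

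By \eqref{links}, and for large $s_0$, a medium link and its stretch contribute at most $Ce^{6ds_i}\le e^{7ds_i}$. A tall link, carrying its factor $e^{h/16}$, and its stretch contribute at most
\[
Ce^{6ds_i}e^{-s_{i+1}/16}=Ce^{-ds_i}\le1 .
\]
Summing over $i$ and over the positions gives
\[
Z_n(e^{X_s/16})\le1+CJe^{6ds}\,e^{\eta n/2}\,e^{7dM_0n/J}\le C_\eta e^{\eta n}.\qedhere
\]
\end{proof}

\paragraph{Near-tangencies:-}
Fix $\varepsilon>0$ by $e^{(2d^2+6d+1)\varepsilon}=\lambda^{-1/8}$. A word $(O_{-\ell},\dots,O_\ell)$ is a \emph{window} of radius $\ell$. It is \emph{safe} if every path with this word has the following three properties:
\begin{itemize}
\item[(S1)] $c_0\ge e^{-2\varepsilon\ell}$;
\item[(S2)] the flight from $q_0$ to $q_1$ meets no third ball;
\item[(S3)] each of $(-\ell,0)$ and $(0,\ell)$ contains at least $\ell/2$ good indices.
\end{itemize}

\begin{lemma}\label{safe}
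There is $\sigma_0>0$ such that the segments whose word is an unsafe window of radius $\ell$ have $Z\le Ce^{-\sigma_0\ell}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{crude} we may take $\ell$ large. The segments having more than $\ell/10$ indices with $c_k<2\theta$ contribute at most $C_0^{2\ell}(2\theta)^{\ell/20}=e^{-\ell}$. Those which are not $\varepsilon\ell$-regular contribute at most $Ce^{-\varepsilon\ell/32}$, by Lemma~\ref{main} with $\eta=\varepsilon/64$. Let $E$ be the set of the remaining segments with unsafe words.

Let $x\in E$, and let $x'$ be any path with the same word. We have $c_k=|v_k-v_{k-1}|/2$ and $\sum|\Delta v_k|^2\le C$. So all but boundedly many indices with $c_k\ge2\theta$ are good for $x'$, and (S3) holds. Lemma~\ref{contr} gives $c_0'\ge e^{-\varepsilon\ell}-C\lambda^{\ell/2}$, so (S1) holds. It also shows that the central flights of $x$ and $x'$ are within $\zeta=C\lambda^{\ell/2}e^{\varepsilon\ell/2}$ of each other.

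Thus (S2) must fail. The central flight of some path meets a third ball $O$, which that of $x$ avoids. For every path with this word, the distance from the central flight to the centre of $O$ is then within $2\zeta$ of the radius of $O$. Since $2\zeta<\tau_{\min}$, this distance is attained inside the flight, so the same holds for the line of the flight.

For a given $O$, such lines have $\mu$-measure at most $C\zeta$, because $\mu$ is a multiple of the invariant measure on oriented lines. By Lemma~\ref{free}(b), $O$ lies within $Ce^{2d\varepsilon\ell}$ of $O_0$, which leaves at most $Ce^{2d^2\varepsilon\ell}$ choices. Lemma~\ref{vol}, applied at the central index, gives
\[
Z(E)\le Ce^{(6d+2d^2+1)\varepsilon\ell}\lambda^{\ell/2}=C\lambda^{3\ell/8}.\qedhere
\]
\end{proof}

\paragraph{Symbolic dynamics:-}
For a bi-infinite word, let $\rho(j)$ be the least radius of a safe window centred at $j$, or $\infty$ if there is none. Given a large integer $N$, call $m$ a \emph{cut} if
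\[
\rho(j)\le N+|j-m|\qquad\text{for all }j .
\]
By \eqref{upper} and Lemma~\ref{safe}, the probability that $0$ is not a cut is at most $C\sum_je^{-\sigma_0(N+|j|)}<1$. By ergodicity, almost every orbit has infinitely many cuts in both directions.

Conversely, take any word with a cut at $m$. It has a bi-infinite path, obtained as a limit of finite ones, and (S1) and (S2) make this path a true orbit. For every $k$,
\begin{equation}\label{cut}
c_k\ge e^{-2\varepsilon(N+|k-m|)},\qquad
\#\{\text{good indices strictly between $m$ and $k$}\}\ge\tfrac12|k-m|-N .
\end{equation}
To see the second bound for $k>m$, step from $k$ to $k-\rho(k)$ and repeat until $m$ is reached or passed. The overshoot is at most $N$, and (S3) applies to each step. The case $k<m$ is symmetric. By \eqref{cut} and Lemma~\ref{contr}, the orbit is unique.

The \emph{marker} of a cut $m$ is the word on $[m-N,m+N]$. There are finitely many markers, by \eqref{cut} and Lemma~\ref{free}(b). If $m<m'$ are consecutive cuts, the word on $[m-N,m'+N]$ is a \emph{block} of length $m'-m$.

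Blocks can be glued freely along equal markers. Indeed, for $j\in[m,m']$ the window of radius $\rho(j)$ lies inside the block, so the block determines $\rho(j)$. In a glued word, $\rho(j)$ is thus at most $N$ plus the distance to the nearest junction, and every junction is a cut. For an index in $(m,m')$, the cut conditions with $j\notin(m,m')$ hold automatically, and the others depend only on the block. So gluing creates no new cuts.

\begin{lemma}\label{blocks}
If $N$ is large enough, the blocks of length $l$ satisfy $\sum\sup w(x_{[0,l]})\le Ce^{-\sigma l}$. Each supremum is over the orbits having that block between cuts at $0$ and $l$.
\end{lemma}

\begin{proof}
Put $n=l+2N$. By \eqref{split} and \eqref{cut}, $w(x_{[0,l]})\le C_Nw(x_{[-N,l+N]})$. It thus suffices to bound $Z$ for these longer segments, and by Lemma~\ref{crude} we may assume $l\ge2N+2$.

No $m\in(0,l)$ is a cut, so $\rho(j)>N+|j-m|$ for some $j\in(0,l)$. The window of radius $\rho(j)-1\ge N$ about $j$ is unsafe, contains $m$, and lies in the block. By Vitali's covering lemma, some disjoint family of these windows contains at least $(l-1)/3$ indices. It has $p\le n/N$ members, and their radii add up to at least $(l-1)/9\ge n/20$.

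Put $\zeta=\sigma_0/(100d)$, and take $s$ from Lemma~\ref{main} with $\eta=\zeta/32$. These choices do not depend on $N$. Segments with $X_s>\zeta n$ contribute at most $C_\eta e^{-\zeta n/32}$.

Split the other segments at the ends of the chosen windows. The sum of $|\log c_k|$ over these ends is at most $2ps+X_s$. By \eqref{split}, the splitting therefore costs at most $(Ce^{ds})^{2p}e^{\sigma_0n/100}$. The windows contribute at most $C^pe^{-\sigma_0n/20}$, by Lemma~\ref{safe}. The remaining pieces contribute at most $C_\eta^{p+1}e^{\sigma_0n/100}$, by Lemma~\ref{main}. For large $N$, the number of placements of the windows, times the constants raised to the power $p$, is at most $Ce^{\sigma_0n/100}$. The total is at most $Ce^{-\sigma_0n/50}$.
\end{proof}

Fix such an $N$. It remains to identify the law of the sequence of blocks.

\begin{proposition}
There is a set $Y\subset M$ of positive measure, lying over a single ball, whose first-return map is isomorphic to a full shift on a countable alphabet. The measure $\nu=\mu(\cdot\,|Y)$ is the Gibbs measure of a H\"older potential. The current symbol determines the return time $R$ and the word up to the return, and $\nu(R>n)\le Ce^{-\sigma n}$.
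\end{proposition}

\begin{proof}
Keep only the blocks of positive probability. The return map to the set where $0$ is a cut is coded by the Markov shift of sequences of blocks with matching markers. Let $\hat\mu$ be the induced probability measure, and write $\dots<m_{-1}<m_0=0<m_1<\cdots$ for the cuts. The shift is irreducible by ergodicity, and finitely irreducible because there are finitely many markers.

\emph{The potential.} Put
\[
\varphi_p=\log\frac{w(x_{[m_{-p},m_1]})}{w(x_{[m_{-p},0]})}=\log w(x_{[0,m_1]})-\log\det S_0^{(p)},
\]
where $S_0^{(p)}$ is the form in \eqref{split} for the segment $[m_{-p},m_1]$. These forms decrease with $p$, and by \eqref{cut} they lie between $C^{-1}$ and $C$.

They converge exponentially fast, uniformly in $x$. To see this, take a minimizer $(u_k)$ defining $S_0^{(p')}$, with $p'>p$ and $|u_0|=1$. Let $\mathcal E_k$ be the part of $\HH(u)$ coming from flights and indices to the left of $k$. Replacing $u_i$ by $0$ for $i<k$ shows that $\mathcal E_k\le|u_k|^2/\tau_{\min}$. At a good index we also have $|u_k|^2\le C(\mathcal E_{k+1}-\mathcal E_k)$. So $\mathcal E_k$ drops by a fixed factor at each good index as we move left from $\mathcal E_0\le C$. By \eqref{cut}, $|u_k|^2\le Ce^{-\sigma p}$ at the leftmost good index $k>m_{-p}$, which exists if $p>2N$. The same replacement there gives $S_0^{(p)}\le S_0^{(p')}+Ce^{-\sigma p}$.

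Hence $\varphi=\lim\varphi_p$ exists, and $|\varphi-\varphi_p|\le Ce^{-\sigma p}$. Its Birkhoff sum $\Phi_p$ over $p$ blocks telescopes, and \eqref{split} gives
\begin{equation}\label{birk}
\Phi_p=\log w(x_{[0,m_p]})+O(1).
\end{equation}

Suppose that $x$ and $x'$ share the blocks numbered $-p,\dots,p$. Consider an index $k$ between $m_{-p}$ and $m_{p+1}$, at distance $z$ from the nearer one. By \eqref{cut} and Lemma~\ref{contr}, its term in \eqref{dist} is at most $C\lambda^{z/2}e^{3\varepsilon z}\le C\lambda^{z/4}$. For $p\ge2$, the values of $\varphi_{\lfloor p/2\rfloor}$ at $x$ and $x'$ thus differ by at most $C\lambda^{p/8}$. For $p\le1$, the same bound on the terms shows that $\varphi(x)-\varphi(x')$ is bounded. So $|\varphi(x)-\varphi(x')|\le Ce^{-\sigma p}$ for all $p\ge0$; that is, $\varphi$ is H\"older.

\emph{The measure.} By Lemma~\ref{blocks}, the sum of $\sup e^\varphi$ over all blocks is finite. On a finitely irreducible shift, a H\"older potential with this property has an invariant ergodic Gibbs measure $\hat\nu$ \cite{MU}. This measure gives a cylinder of $p$ blocks a mass comparable to $e^{\Phi_p-pP(\varphi)}$, where $P(\varphi)=\lim p^{-1}\log\sum\sup e^{\Phi_p}$. (A two-sided potential is first made one-sided by adding a bounded coboundary \cite{Bow}.)

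A string of blocks is determined by its word on $[0,m_p]$ and its two end markers. So for $\zeta>0$, \eqref{birk} and Lemma~\ref{main} give
\[
\sum_p\sum_{\text{cylinders}}\sup e^{\Phi_p-\zeta m_p}\le C\sum_nZ_n(1)e^{-\zeta n}<\infty .
\]
Thus $P(\varphi-\zeta m_1)\le0$ for $\zeta>0$. This function of $\zeta$ is convex, and by Lemma~\ref{blocks} it is finite near $0$. It is therefore continuous at $0$, and $P(\varphi)\le0$.

By \eqref{upper} and \eqref{birk}, $\hat\mu\le Ce^{pP(\varphi)}\hat\nu$ on cylinders of $p$ blocks. It follows that $P(\varphi)=0$ and $\hat\mu\ll\hat\nu$. Since $\hat\mu$ is invariant and $\hat\nu$ is ergodic, $\hat\mu=\hat\nu$.

\emph{The full shift.} Let $Y$ be the set where $0$ is a cut with one chosen marker. The strings of blocks between successive occurrences of that marker form a full shift. The measure $\nu$ is Gibbs for the sum of $\varphi$ over a string, which is again H\"older.

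By the Gibbs property, whatever the earlier blocks are, the chosen marker occurs within a fixed number of further blocks with probability bounded below. By Lemma~\ref{blocks}, the length of the next block also has a uniformly bounded conditional exponential moment. If $R>n$, then either the return takes more than $\zeta n$ blocks, or the first $\lfloor\zeta n\rfloor$ blocks have total length more than $n$. For small $\zeta$, both events are exponentially unlikely.
\end{proof}

The symbols of such a shift are exponentially $\psi$-mixing \cite{AD}. That is, if $E_1$ depends on the symbols numbered $\le0$ and $E_2$ on those numbered $\ge k$, where $k\ge1$, then
\begin{equation}\label{psi}
|\nu(E_1\cap E_2)-\nu(E_1)\nu(E_2)|\le Ce^{-\sigma k}\nu(E_1)\nu(E_2).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T3}]
The one-sided shift and $R$ define a Young tower with exponential tails, which is aperiodic because $T$ is mixing. On such a tower, probability measures on the base with uniformly H\"older log-densities converge to equilibrium in total variation, at a uniform exponential rate \cite{Y99}.

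Condition on all symbols up to the one in progress at collision $0$, and on the position within it. The later symbols then have a law of this kind. The symbol in progress ends before collision $n/2$, except with exponentially small probability. So bounded functions of the word up to collision $0$ and of the word from collision $n$ onwards, both taken modulo $\LL$, have exponentially small covariance.

By (S1), (S3) and Lemma~\ref{contr}, a safe window of radius $\ell$ fixes the central state to within $C\lambda^{\ell/2}e^{\varepsilon\ell}$. By Lemma~\ref{safe}, a H\"older function is therefore exponentially close in $L^1(\mu)$ to a uniformly bounded function of the window. Take $\ell=\lfloor n/3\rfloor$.
\end{proof}

\paragraph{Normal diffusion:-}
Call the motion between two visits to $Y$ an \emph{excursion}. Let $U$ be its duration, and let $K\in\LL$ be the vector between the centres of its first and last balls. Then $K$ is a function of the symbol, and $|K|\le U+C$. The duration $U$ is comparable to a function of the symbol, namely the sum of the distances between successive centres.

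Write $\E$ for the mean under $\nu$, and $\kappa=\tau v$ for the flight vector. Kac's formula $\E\sum_{k<R}f\circ T^k=\E R\int f\,d\mu$ gives $\bar U:=\E U=\bar\tau\,\E R$. It also gives $\E K=0$, since $K$ differs from the sum of the flight vectors by a bounded coboundary, and $\int\kappa\,d\mu=\bar\tau\mean v=0$.

Suppose that $F(t)\le t^{-\alpha+o(1)}$ and $1\le p<p'<\alpha+1$. By \eqref{tail} and H\"older's inequality,
\begin{equation}\label{Lp}
\|U\|_{L^p(\nu)}\le C\|\tau\|_{L^{p'}(\mu)}\sum_{k\ge0}\nu(R>k)^{1/p-1/p'}<\infty .
\end{equation}

Number the excursions so that the one in progress at time $0$ has index $0$. Their law is then $U_0\,d\nu/\bar U$. If excursion $p(t)$ is in progress at time $t\ge1$, then $p(t)\le Ct$ and $p(t)/t\to1/\bar U$ almost surely. Moreover,
\begin{equation}\label{sum}
\Big|\rr(t)-\sum_{0<i<p(t)}K_i\Big|\le\min(U_0,t)+\min(U_{p(t)},t)+C .
\end{equation}
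The limit laws below are unchanged when $\nu$ is replaced by an absolutely continuous law \cite{Zw}.

Suppose now that there is no free slab. By Lemma~\ref{free}(a) if $g\le d-2$, and by (II) if $g=d-1$, we have $F(t)\le Ct^{-\alpha}$ for some $\alpha>1$. So $U$ and $K$ are in $L^2$. By \eqref{psi}, the sums of the $K_i$ obey the invariance principle \cite{Bil}, with covariance $\Sigma_0=\sum_{i\in\mathbb Z}\E\,K_0\otimes K_i$. Also $\max_{0\le i\le Ct}U_i=o(\sqrt t)$ almost surely. A change of time in \eqref{sum} gives the Brownian limit in Theorem~\ref{T1}(a), with $\Sigma=\Sigma_0/\bar U$.

To show that $\Sigma$ is positive definite we pass to a larger torus, an idea from \cite{C94} which is also used in \cite{CCL}. Suppose that $e\cdot\Sigma_0e=0$ for some vector $e\ne0$. Let $\mathcal P$ be the transfer operator of the one-sided shift. The series $u=\sum_{n\ge1}\mathcal P^n(e\cdot K)$ converges to a H\"older function \cite{AD}, and $e\cdot K$ is the coboundary of $u$ plus a reverse martingale difference. The latter has variance $e\cdot\Sigma_0e$, so it vanishes. By continuity the coboundary identity holds at the fixed points of the shift, which gives $e\cdot K=0$ for every symbol.

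All values of $K$ then lie in a proper sublattice $\LL'\subset\LL$ of finite index. For the billiard on $\mathbb R^d/\LL'$, each lift of $Y$ is invariant under the return map to the union of the lifts. This contradicts (I).

\paragraph{Free slabs:-}
Now suppose that there is a free slab. A particle starting uniformly in $H$ stays there up to time $t$ with probability $(1-t|v\cdot\nn_H|/W_H)_+$. Staying in two different slabs has probability $O(t^{-2})$. Integrating over $v$ and using (II), we obtain
\[
t\,\mean{v\otimes v\,;\ \text{no collision up to time }t}\to A .
\]
The mean here equals $\bar\tau^{-1}\int v\otimes v\,(\tau-t)_+\,d\mu$. We integrate in $t$, using $\mu(\tau>t)\le Ct^{-2}$, to get
\begin{equation}\label{second}
\int_{\tau\le b}\kappa\otimes\kappa\,d\mu=(2\bar\tau A+o(1))\log b .
\end{equation}
As in the planar case \cite{SV}, we must show that long flights within one excursion neither cancel nor reinforce each other.

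\begin{lemma}\label{two}
$\E\sum_{0\le j<k<R}\tau_j\tau_k<\infty$.
\end{lemma}

\begin{proof}
Let $k\ge1$, and consider the event $E=\{L\le\tau_0<2L,\ L'\le\tau_k<2L'\}$, with $L$ and $L'$ larger than a fixed constant. By Lemma~\ref{free}(b), $c_1\le CL^{-1/(2d)}<\theta$ and $c_k\le CL'^{-1/(2d)}<\theta$.

Choose points $z,z'$ in the middle thirds of the two flights, at times $t,t'$. They are the free ends of a segment with $k+1$ flights. By the second formula in \eqref{w}, $d\mu\,dt\,dt'$ is a constant multiple of $w\,dz\,dz'$. So $LL'\mu(E)\le CZ(E')$, where $E'$ is the set of these segments.

Split each segment at its first and last good interior indices. By Lemma~\ref{crude}, the first piece, summed over its number $m\ge2$ of flights, contributes at most
\[
\sup c_1^{1/4}\sum_mC_0^m\theta^{(m-1)/4}\le CL^{-1/(8d)}.
\]
The last piece likewise contributes at most $CL'^{-1/(8d)}$. The middle piece contributes at most $C_\eta e^{\eta k}$, by Lemma~\ref{main}. Segments with no good interior index contribute at most $C_0^{k+1}\theta^{k/4}\sup(c_1c_k)^{1/8}$. In all,
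\[
\mu(E)\le C_\eta e^{\eta k}(LL')^{-1-1/(16d)} .
\]

Put $p=1+1/(32d)$ and sum over dyadic $L$ and $L'$. Where one of the two flights is bounded, use $\tau\in L^p(\mu)$ instead. This gives $\|\tau_0\tau_k\|_{L^p(\mu)}\le C_\eta e^{\eta k}$ for every $\eta>0$. By H\"older's inequality, the mean in the lemma is at most $C_\eta\sum_kke^{\eta k}\nu(R>k)^{1-1/p}$, which is finite for small $\eta$.
\end{proof}

Let $\kappa^*$ be the longest flight vector of an excursion, $\tau^*$ its length, and $U'=U-\tau^*$. Then $U'^2\le U^2-\tau^*U\le\sum_{j\ne k}\tau_j\tau_k$. By Lemma~\ref{two}, $U'$ and $K-\kappa^*$ are in $L^2(\nu)$. Kac's formula gives $\nu(\tau^*>t)\le Ct^{-2}$, and so
\begin{equation}\label{Utail}
\nu(U>t)\le Ct^{-2}.
\end{equation}

Let $\pi_b(z)=z\min(1,b/|z|)$, which is a $1$-Lipschitz truncation. The matrices $\pi_b\kappa^*\otimes\pi_b\kappa^*$ and $\sum_{k<R}\kappa_k\otimes\kappa_k1_{\tau_k\le b}$ differ in norm by at most $U'^2+b^21_{\tau^*>b}$, whose mean is bounded. Also $\|\pi_bK-\pi_b\kappa^*\|_{L^2}\le C$. Kac's formula and \eqref{second} therefore give
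\[
\E\,\pi_bK\otimes\pi_bK=(2\bar UA+o(1))\log b .
\]

For a sum of $n$ excursions take $b=\sqrt n(\log n)^{1/4}$. By \eqref{Utail}, truncation changes no term with probability tending to $1$, and $n|\E\pi_bK|=o(\sqrt n)$. By \eqref{psi}, the covariance of two truncated terms at distance $k\ge1$ is at most $Ce^{-\sigma k}(\E|K|)^2$. So the truncated sum has covariance $(\bar UA+o(1))\,n\log n$, while its terms are $o(\sqrt{n\log n})$. Lindeberg's condition suffices for the central limit theorem for uniformly $\phi$-mixing arrays \cite{Ut}. Hence $\sum_{i=1}^nK_i/\sqrt{n\log n}$ converges to the centred Gaussian with covariance $\bar UA$.

To change time we use Shao's maximal inequality \cite{Sh}. Under \eqref{psi}, it states that a centred function $X$ of one symbol satisfies, for $q\ge2$,
\begin{equation}\label{ros}
\E\max_{p\le n}\Big|\sum_{i=1}^pX_i\Big|^q\le C_q\big[(n\E|X|^2)^{q/2}+n\E|X|^q\big].
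\end{equation}
With $q=2$, it shows that changing $n$ by at most $\zeta n$ changes the centred truncated sum by at most $C\sqrt{\zeta n\log n}$ in $L^2$. We may thus replace $p(t)$ by $\lfloor t/\bar U\rfloor$ in \eqref{sum}. The right side of \eqref{sum} is $O(\sqrt t)$ in probability, by \eqref{Utail}. This proves the limit law in Theorem~\ref{T1}(b).

\paragraph{Moments of the displacement:-}
Let $q\ge2$, let $t$ be large, and put $V=\min(U,t)$. Every $K_i$ in \eqref{sum} equals $\pi_{2t}K_i$. We have $|\pi_{2t}K|\le CV$ and, since $\E K=0$, also $|\E\pi_{2t}K|\le C\E[U;U>t]$. By \eqref{psi}, the law of the symbols with $i\ge1$ under $U_0\,d\nu/\bar U$ has bounded density with respect to $\nu$. So \eqref{sum} and \eqref{ros} give
\begin{equation}\label{mom}
\mean{|\rr(t)|^q}\le C_q\Big[(t\E V^2)^{q/2}+t\E V^q+\E(UV^q)+\big(t\E[U;U>t]\big)^q\Big].
\end{equation}

Suppose there is no free slab, and $F(t)\le t^{-\alpha+o(1)}$ with $\alpha>1$. For any $1<\alpha'<\alpha$ we have $U\in L^{\alpha'+1}$ by \eqref{Lp}, so the right side of \eqref{mom} is at most $C(t^{q/2}+t^{q-\alpha'})$. With $q=2\alpha'$, this shows that $|\rr(t)|^2/t$ is uniformly integrable. The second moments therefore converge to those of the limit, which completes Theorem~\ref{T1}(a).

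If there is a free slab, then $\alpha=1$, and \eqref{Utail} bounds the right side of \eqref{mom} by $C[(t\log t)^{q/2}+t^{q-1}]$. For $q=2$ this is at most $Ct\log t$. The matching lower bound follows from the limit law and Fatou's lemma, which completes Theorem~\ref{T1}(b).

These estimates give the upper bound in Theorem~\ref{T2} for $q\ge2$, and Jensen's inequality extends it to $q<2$. Conversely, the limit laws give $\mean{|\rr(t)|^q}\ge C^{-1}t^{q/2}$, and the particles which have not collided give $\mean{|\rr(t)|^q}\ge t^qF(t)$. This proves Theorem~\ref{T2}.

\medskip

To conclude, a free slab is the only obstruction to normal diffusion in a crystal of disjoint spheres. For example, consider the cubic crystal of \cite{San}, with spheres of radius $0.4$ at the corners of the unit cell and of radius $0.4$ or $0.21$ at its centre. Both versions have a finite, positive diffusion coefficient, and $\gamma(q)=\max(q/2,q-2)$. The dimension of the largest free subspace does not by itself determine the moments: a free hyperplane of zero width gives normal diffusion, with a crossover at $q=\min\{4,\,2(d+2)/(d-2)\}$.

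Our proof uses disjointness and strict convexity. It does not cover overlapping scatterers or hard-sphere fluids, which are also discussed in \cite{San}. In the superdiffusive case we have determined the covariance of the limit law, but only the order of the mean-squared displacement.

\end{document}
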